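# Large KAM tori for the Degasperis–Procesi equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a KAM theorem, with no restriction on the size of the solutions, for the quasi-linear Hamiltonian equations
$$u_t+J\big(\tfrac12u^2+\varepsilon f_u(x,u)\big)=0,\qquad J=(1-\partial_{xx})^{-1}(4-\partial_{xx})\partial_x,\qquad x\in\mathbb T:=\mathbb R/2\pi\mathbb Z .$$
For $\varepsilon=0$ this is the Degasperis–Procesi equation. For every finite set of Fourier modes we construct a global family of finite gap tori. These families are dense among the states of positive momentum. For small $\varepsilon$ most of the tori persist, and the perturbed tori are reducible and linearly stable. The non-degeneracy of the frequencies is obtained from the peakon limit. The iteration is performed in Lagrangian coordinates, where no pseudo differential calculus is needed.

**Contents.** 1. Introduction. 2. Functional setting. 3. Finite gap tori. 4. Non-degeneracy of the frequencies. 5. The KAM scheme. 6. Measure estimates and conclusions. A. A technical lemma.

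## 1 Introduction

Most KAM theorems for PDEs describe a small neighbourhood of an equilibrium. To reach solutions of arbitrary size one perturbs the finite gap tori of an integrable equation. For semilinear perturbations of KdV this was done by Kuksin [18] and Kappeler–Pöschel [15]. Berti–Kappeler–Montalto [4] treated quasi-linear perturbations of KdV, extending the methods of [1]. These works rely on the strong dispersion of KdV and on the spectral theory of Hill's operator. Here we consider an equation whose dispersion is asymptotically linear and whose Lax operator is of third order.

The **Degasperis–Procesi (DP) equation** [7, 8] is
$$m_t+um_x+3u_xm=0,\qquad m:=u-u_{xx}.\tag{1.1}$$
It is the case $\varepsilon=0$ of
$$u_t+J\big(\tfrac12u^2+\varepsilon f_u(x,u)\big)=0,\qquad J=\partial_x+3(1-\partial_{xx})^{-1}\partial_x .\tag{1.2}$$
We write $\langle\cdot\rangle$ for the average. Equation (1.2) preserves $\langle u\rangle$ and is Hamiltonian for the form $\Omega(v_1,v_2):=\langle v_2\,J^{-1}v_1\rangle$. The perturbation has the same order as the equation. A positive mean can be scaled to one, and we work in
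$$\mathcal U:=\{u\in H^4(\mathbb T,\mathbb R):\ \langle u\rangle=1,\ m>0\}.$$
The substitution $u\to1-u$, $t\to-t$ gives the form of the equation used in [9, 10].

Feola, Giuliani and Procesi [9] proved reducibility for the linearization of (1.1) at quasi-periodic functions close to $u=1$. In [10] they constructed KAM tori close to $u=1$. There $f=f(u)$ vanishes to order nine at the equilibrium, and the excited modes must be large and relatively close to one another. They observe that bifurcation from finite gap solutions would give large tori. They also note that it was unclear whether the algebro-geometric solutions of [11] are real invariant tori. We carry out this program.

**Theorem 1.** *Let $f\in C^\infty(\mathbb T\times\mathbb R,\mathbb R)$ and let $\mathcal V\subset\mathcal U$ be open and nonempty. For all sufficiently small $|\varepsilon|$, equation (1.2) has smooth, linearly stable, quasi-periodic solutions with initial data in $\mathcal V$.*

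Scaling gives a result with no small parameter.

**Corollary 2.** *Assume $|\partial_x^a\partial_u^bf|\le C_{ab}\,u^{3-\vartheta-b}$ for $u\ge1$, all $a,b$ and some $\vartheta>0$. For every $\nu\ge1$ and all large $\varkappa$, equation (1.2) with $\varepsilon=1$ has linearly stable quasi-periodic solutions with $\nu$ frequencies, mean $\varkappa$, and oscillation comparable to $\varkappa$.*

Both statements follow from Theorems 1.1 and 1.2 below.

**Notation.** Let $S\subset\{1,2,\dots\}$ have $\nu\ge1$ elements, with $\nu$ finite. Put $S^\perp:=\{j\in\mathbb Z\setminus\{0\}:|j|\notin S\}$, and let $H_S$ be the span of $\cos kx,\sin kx$, $k\in S$. The spaces $L_0^2$, $H_0^p$ consist of functions of zero mean.

**Theorem 1.1 (Finite gap tori).** *For every $S$ there is a closed, connected, real analytic symplectic manifold $M_S\subset\mathcal U$ of dimension $2\nu$ with the following properties.*

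*(i) It consists of analytic functions, contains $u=1$ with tangent space $H_S$, and is unbounded in $C^2$.*

*(ii) Outside finitely many closed submanifolds of codimension two, it is foliated by Lagrangian tori invariant under (1.1). We denote this part by $M_S^\circ$.*

*(iii) The union of all the $M_S^\circ$ is dense in $\mathcal U$.*

Near each torus there are analytic action-angle coordinates $U_0:\mathbb T^\nu\times\mathcal O\to M_S^\circ$, where $\mathcal O\subset\mathbb R^\nu$ is a closed ball. In them the solutions of (1.1) read $U_0(\theta+\omega_0(\xi)t,x;\xi)$. Our main result is the following.

**Theorem 1.2 (Large KAM tori).** *Fix any $S$, any such chart, $f\in C^\infty$ and $s\in\mathbb N$. There are compact sets $\mathcal O_\varepsilon\subset\mathcal O$, with $|\mathcal O\setminus\mathcal O_\varepsilon|\to0$ as $\varepsilon\to0$, such that the following holds for $\xi\in\mathcal O_\varepsilon$.*

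*(i) (Existence) Equation (1.2) has a solution $U(\omega t,x)$, where $U\in C^\infty(\mathbb T^{\nu+1})$ and $\omega$ is diophantine. Uniformly in $\xi$,*
$$\|U-U_0(\cdot\,;\xi)\|_{C^s}+|\omega-\omega_0(\xi)|\to0\quad\text{as }\varepsilon\to0 .$$
*If $f$ is analytic, then $U$ can be taken analytic.*

*(ii) (Reducibility) There are real operators $\Psi(\theta)$, uniformly bounded with their inverses on each $H_0^p$, $p\ge0$, such that $v=\Psi(\omega t)h$ transforms the linearized equation into*
$$h_t+\big(B\oplus\operatorname{diag}_{j\in S^\perp}(\mathrm id_j)\big)h=0 .$$
*The $d_j$ are real, $B$ acts on $H_S$, $B^2=0$, and $\Psi$ maps the range of $B$ into the tangent space of the torus.*

*The $C^\infty$ statements are uniform for $f$ in bounded subsets of $C^\infty$.*

Some comments are in order.

- Linear stability means (ii): solutions of the linearized equation are bounded, up to a linear drift along the torus.
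- There are no external parameters, no conditions on $S$ and no symmetry assumptions on $f$.
- We give no rate for the measure and do not follow the constants as the tori shrink to $u=1$. The regime of [10], where the amplitude is the only small parameter, is therefore not covered.

### 1.1 Strategy of the proof

**Step one.** Following McKean [20], we use a Floquet solution to reduce the Lax operator to second order. When $m>0$ this reduction is global, and an identity shows that its monodromy turns monotonically with the spectral parameter. So the real spectral theory resembles that of Hill's operator. We define $M_S$ by closing the gaps outside $S$. Each torus then carries a transport speed $c$ and real frequencies $d_j=-d_{-j}=cj+O(1/j)$. The $d_k$, $k\in S$, are its own frequencies, and the others are its Floquet exponents.

**Step two.** The Melnikov conditions require the following.

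**Theorem 1.3 (Non-degeneracy).** *The components of $\omega_0$ and $c$ are linearly independent functions on $\mathcal O$. For $\ell\in\mathbb Z^\nu$ and distinct $j,j'\in S^\perp$, neither $\omega_0\cdot\ell+d_j$ nor $\omega_0\cdot\ell+d_j-d_{j'}$ vanishes identically.*

In [10] the analysis of the twist matrix at $u=1$ leads to the restriction on $S$. We continue a hypothetical linear relation to travelling waves close to a peakon. There the frequencies have explicit expansions in a logarithmically small parameter, and these expansions are linearly independent.

**Step three.** We solve three equations by one Newton scheme: for the torus, for the diffeomorphism that straightens its transport field, and for the Floquet frame. In the straightened coordinate the linearized operator is a constant vector field plus an explicit operator of order $-1$. This replaces the Egorov analysis of [9].

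## 2 Functional setting

**Analytic norms.** For a function of $(\theta,y)\in\mathbb T^{\nu+1}$, $\|\cdot\|_\sigma$ is the supremum of its holomorphic extension to the strip of width $\sigma$. For operators $Q(\theta)$ on $L_0^2$, let $Q(\theta,z)$ be the conjugate of $Q(\theta)$ by the translation $y\mapsto y+z$. We require a holomorphic extension in $(\theta,z)$ to the strip, and set
$$|Q|_\sigma:=\sup\|Q(\theta,z)\partial_y\|_{\mathcal L(L_0^2)} .$$
This is an algebra norm on operators of order $-1$. We have $[\partial_y,Q]=\partial_zQ$ and $\|Qh\|_{\sigma-\delta}\le C\delta^{-1}|Q|_\sigma\|h\|_\sigma$. The Fourier matrix of $Q$ satisfies
$$|j'|\,|Q_j^{j'}(\ell)|\le|Q|_\sigma\, e^{-\sigma(|\ell|+|j-j'|)} .\tag{2.1}$$
Conversely, summing over the diagonals, such a bound controls $|Q|_{\sigma-\delta}$ up to a factor $C\delta^{-\nu-1}$.

**The Lax pair.** Put $\mathcal D:=\partial_x^3-\partial_x$. By [7], equation (1.1) is the compatibility condition of
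$$\mathcal D\varphi=\lambda m\varphi,\qquad \varphi_t=\lambda^{-1}\varphi''-u\varphi'+u'\varphi .\tag{2.2}$$
Let $\Sigma(\lambda)$ be the solution space of the first equation, and let $M(\lambda)\varphi:=\varphi(\cdot+2\pi)$. The symmetric form
$$[\chi,\varphi]:=\chi\varphi''-\chi'\varphi'+\chi''\varphi-\chi\varphi\quad\text{satisfies}\quad[\chi,\varphi]'=\chi\mathcal D\varphi+\varphi\mathcal D\chi .$$
It puts $\Sigma(-\lambda)$ and $\Sigma(\lambda)$ in duality, and $M(-\lambda)$ is the inverse adjoint of $M(\lambda)$. With $F(\lambda):=\operatorname{tr}M(\lambda)$, the multipliers are the roots of $\varrho^3-F(\lambda)\varrho^2+F(-\lambda)\varrho-1$. If a dot denotes a variation of $(\lambda,m)$, then
$$[\chi,M^{-1}\dot M\varphi]=\int_0^{2\pi}(\dot\lambda m+\lambda\dot m)\chi\varphi\,dx .\tag{2.3}$$

A *Floquet pair* at $\mu>0$ consists of Floquet solutions $\psi\in\Sigma(\mu)$, $\chi\in\Sigma(-\mu)$, possibly complex, with reciprocal multipliers. It defines the periodic functions
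$$g:=\psi\chi,\qquad w:=\psi'\chi-\psi\chi',\qquad v:=(\psi'\chi'-\psi\chi)' .$$

**Lemma 2.1.** *(i) We have $(1-\partial_{xx})v=\mu(3mw'+m'w)$ and $\Omega(v,\dot u)=-\frac13\langle g\dot m\rangle$.*

*(ii) If $u$ solves (1.1) and $\psi,\chi$ evolve by (2.2), then $v_t+J(uv)=0$, $\Omega(v,u_t)=0$, and $[\chi,\psi]$ is constant.*

*(iii) Let $(\varphi,\tilde\varphi)$ be a Floquet pair at $\lambda>0$. Then $\int\varphi\tilde\varphi\,(3mw'+m'w)$ vanishes if $\lambda\ne\mu$. If $\lambda=\mu$ it equals*
$$[\tilde\varphi,\psi]\textstyle\int m\chi\varphi-[\chi,\varphi]\int m\tilde\varphi\psi .$$

*Proof.* (i) Put $h=\psi'\chi'$. Differentiation gives
$$3h=g''-g-[\chi,\psi],\qquad 4h'-h'''=\mu(3mw'+m'w).$$
Hence $v=Jh$, and both formulas follow.

(ii) From (2.2), $h_t=-uv$, which gives the equation for $v$. Next, $\mu m_t\psi=(\mathcal D-\mu m)\psi_t$. Integrating against $\chi$ gives $\langle gm_t\rangle=0$, and similarly $\langle gm'\rangle=0$. Finally $[\chi,\psi]=-\langle g+3h\rangle$ and $g_t=\mu^{-1}w'-ug'+2u'g$, so $[\chi,\psi]_t=\langle gm'\rangle=0$.

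(iii) For $\varphi\in\Sigma(\lambda)$ put
$$\mathcal C(\lambda)\varphi:=\psi\,\frac{[\chi,\varphi]}{\lambda-\mu}-\chi\,\frac{[\psi,\varphi]}{\lambda+\mu}.\tag{2.4}$$
The two fractions are primitives of $m\chi\varphi$ and $m\psi\varphi$. So the 2-jet of $\mathcal C\varphi$ is computed by treating them as constants and adding $mw\varphi$ to the second derivative. Since $\psi[\chi,\varphi]-\chi[\psi,\varphi]=w\varphi'-w'\varphi$, we obtain
$$(\mathcal D-\lambda m)\mathcal C\varphi=(3mw'+m'w)\varphi .\tag{2.5}$$
For $\lambda\ne\mu$, integrate against $\tilde\varphi$; the boundary term is periodic. For $\lambda=\mu$, replace the first fraction by $\int_0^xm\chi\varphi$. Then the right side of (2.5) acquires the term $m\psi[\chi,\varphi]$, and the boundary term is $[\tilde\varphi,\psi]\int m\chi\varphi$. ∎

**Liouville coordinates** (see [7, 13]). Given $u\in\mathcal U$, define a circle diffeomorphism $X$ and a potential $q$ by
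$$X_y=\langle m^{1/3}\rangle\, m(X)^{-1/3},\qquad\langle X-y\rangle=0,\qquad q:=\frac{X_{yyy}}{X_y}-\frac32\frac{X_{yy}^2}{X_y^2}-\frac12X_y^2 .\tag{2.6}$$
The substitution $\varphi\circ X=X_y\phi$ turns the first equation in (2.2) into
$$\mathsf L\phi:=(\partial_y^3+2q\partial_y+q_y)\phi=\eta\phi,\qquad\eta=\lambda\langle m^{1/3}\rangle^3 .$$
The form $[\cdot,\cdot]$ becomes $\tilde\phi\phi''-\tilde\phi'\phi'+\tilde\phi''\phi+2q\tilde\phi\phi$. A variation $\dot X=X_y\beta$ gives $\dot q=\mathsf L\beta$.

The functions $X_y^{-1/2}e^{\pm X/2}$ are positive solutions of Hill's equation $\phi''+\frac12q\phi=0$, with multipliers $e^{\pm\pi}$. Every element of $L^2_0$ has exactly one shift by a constant for which such solutions exist, because Hill's discriminant decreases from $+\infty$ to $2$, with nonzero derivative, below the spectrum. Also $X$ determines $m$, since $\langle m\rangle=1$. Hence $u\mapsto q-\langle q\rangle$ is a homeomorphism $\mathcal U\to L_0^2$ that commutes with translations. We use it as a chart. In this chart $\langle q\rangle$, $X\in H^3$ and the monodromy based at $X(0)$ are analytic.

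## 3 Finite gap tori

### 3.1 Bands and gaps

Let $\lambda>0$. The system for $(\varphi,\varphi',\varphi'')$ has a nonnegative irreducible matrix, so its monodromy has positive entries. By the Perron–Frobenius theorem it has a simple dominant multiplier $\varrho_0>1$. The corresponding Floquet pair satisfies $\psi_0,\psi_0',\chi_0>0$.

The invariant plane $E(\lambda):=\{\varphi\in\Sigma(\lambda):[\chi_0,\varphi]=0\}$ is therefore the solution space of a second order periodic equation. Put
$$\mathcal M:=\varrho_0^{1/2}M|_E\in SL(2,\mathbb R),\qquad\Delta:=\operatorname{tr}\mathcal M .$$
Let $n(\lambda)$ be the mean number of zeros per period of the nonzero elements of $E(\lambda)$. It is continuous in $(\lambda,u)$. It is an integer if $|\Delta|\ge2$, and $\Delta=2\cos\pi n$ otherwise. The $k$-th *gap* is $G_k:=\{\lambda:n(\lambda)=k\}$, $k\ge1$. Let $\mathsf A$ be the compression of $M^{-1}\partial_\lambda M$ to $E$ along $\psi_0$.

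**Lemma 3.1.** *The function $n$ is nondecreasing, and each gap is of one of two types.*

- *Open: $G_k$ is a compact interval, $\mathcal M$ is hyperbolic in its interior, and $\mathcal M$ is a nontrivial Jordan block at its ends.*
- *Closed: $G_k=\{\lambda_k\}$, $\mathcal M(\lambda_k)=\pm1$, and $\mathsf A(\lambda_k)$ has nonreal eigenvalues.*

*Proof.* The function $P:=\psi_0''-\psi_0$ increases and has multiplier $\varrho_0>1$, so it is positive. For real $\varphi\in E$ put $W:=\psi_0\varphi'-\psi_0'\varphi\in\Sigma(-\lambda)$. Direct differentiation gives
$$\big(P\varphi\varphi'+(\varphi''-\varphi)W\big)'=2\lambda m\varphi W+\lambda m\psi_0'\varphi^2+P(\varphi^2+\varphi'^2)+\psi_0(\varphi''-\varphi)^2 .$$
The expression $\mathsf w(\varphi,\varphi_1):=[W,\varphi_1]$ is the Wronskian of $\psi_0,\varphi,\varphi_1$, so it is an area form on $E$. Let $\mathsf n(\varphi)$ be the value at $x=0$ of the quantity differentiated on the left. Its value at $2\pi$ is $\mathsf n(\mathcal M\varphi)$. By (2.3),
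$$2\lambda\,\mathsf w(\varphi,\mathsf A\varphi)+\mathsf n(\varphi)-\mathsf n(\mathcal M\varphi)<0\qquad(\varphi\ne0).\tag{3.1}$$

In a frame of $E(\lambda)$ whose derivative is parallel to $\psi_0$, the matrix $\mathcal M^{-1}\partial_\lambda\mathcal M$ is the traceless part of $\mathsf A$. A change of frame adds $Z-\mathcal M^{-1}Z\mathcal M$, where the traceless matrix $Z(\lambda)$ is arbitrary. Choose $\mathsf w(\varphi,Z\varphi)=\mathsf n(\varphi)/2\lambda$. By (3.1), in the new frame $\mathcal M^{-1}\partial_\lambda\mathcal M$ turns every vector in the same direction.

Hence $n$ is monotone. Also $\partial_\lambda\Delta\ne0$ whenever $|\Delta|\le2$ and $\mathcal M\ne\pm1$, while $|\Delta|<2$ on a punctured neighbourhood of a point where $\mathcal M=\pm1$. At such a point (3.1) shows that $\mathsf A$ has no real eigenvector. Finally $n=0$ for small $\lambda$, and $n\to\infty$ by Lemma A.1. ∎

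At a closed gap let $\psi_+$ and $\psi_-=\overline{\psi_+}$ be eigenvectors of $\mathsf A$. They do not vanish, and we label them so that $\operatorname{Im}(\psi_+'/\psi_+)>0$. They are limits of Floquet solutions at neighbouring values of $\lambda$. Let $\chi_\pm$ be the dual vectors annihilating $\psi_0$. Denote by $g_{\pm k},v_{\pm k}$ the functions $g,v$ of the pairs $(\psi_\pm,\chi_\mp)$. By Lemma 2.1,
$$\Omega(v_k,v_{-k})\ne0,\qquad\Omega(v_{\pm k},v)=0\ \text{ for every Floquet pair at }\mu\ne\lambda_k .\tag{3.2}$$

Now let $u$ vary near a state where $G_k$ is closed. Solve for $\lambda$ so that the diagonal entries of $\mathcal M$, in an analytic frame extending $\psi_\pm$, are equal. The two conjugate off-diagonal entries are then analytic functions of $u$, which vanish exactly when $G_k$ is closed. By (2.3), their differentials at the given state are nonzero multiples of $\Omega(v_{\pm k},\cdot)$.

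### 3.2 The finite gap manifolds

Let $Z_S$ be the set of $u\in\mathcal U$ for which all $G_k$, $k\notin S$, are closed. It is closed, and it contains $u=1$. Define $M_S$ as its connected component containing $1$.

**Proposition 3.2.** *$Z_S$ is an analytic symplectic manifold of dimension $2\nu$. Its elements are analytic jointly in $x$ and in the local coordinates. Its tangent space is the $\Omega$-orthogonal of $\{v_j\}_{j\in S^\perp}$. The union of the $M_S$ is dense in $\mathcal U$.*

*Proof.* By Lemma A.1, for large $k$ the gap $G_k$ is closed if and only if $z_{\pm k}(q)=0$, where $z_{\pm k}=\hat q(\pm k)+O(1/k)$. This holds uniformly on a complex neighbourhood of any compact subset of $L_0^2$. For $N$ large, the remainders with $k>N$ are $O(N^{-1/2})$ in $\ell^2$, and so are their differentials.

By the contraction principle, near this compact set the equations $z_{\pm k}=0$, $k>N$, define an analytic graph $\Gamma$ over the Fourier modes $0<|k|\le N$. Its high modes are $O(N^{-1/2})$. Apply this to the segment from $0$ to a given point of $L^2_0$. We get a path in $Z_{\{1,\dots,N\}}$ from $u=1$ to a state arbitrarily close to the given one. This proves density; the argument is modelled on [5].

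Let $u\in Z_S$. Its small translates lie on $\Gamma$, and translations act analytically on the low modes. Hence $q$, and with it $X$ and $u$, is analytic jointly in the space variable and in the coordinates of $\Gamma$.

For large $k$, the functions $z_{\pm k}$ and those of Section 3.1 are submersions with the same zero set, so their differentials have the same kernel. For $k\le N$, $k\notin S$, we write $z_{\pm k}$ for the functions of Section 3.1. By (3.2), the corresponding $v_{\pm k}$ are tangent to $\Gamma$, and these remaining equations are independent on $\Gamma$. So $Z_S$ is a manifold of dimension $2\nu$ with the stated tangent space $\mathcal T$.

The map $(dz_j)_{j\in S^\perp}$ is onto $\ell^2$, and it sends the span of the $v_j$ onto the finite sequences. Therefore $\mathcal T+\operatorname{span}\{v_j\}$ is dense. A vector of $\mathcal T$ that is $\Omega$-orthogonal to $\mathcal T$ is thus orthogonal to everything, and vanishes. ∎

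The proof also applies to $Z_\emptyset$. This set is therefore discrete and translation invariant, so $Z_\emptyset=\{1\}$. Let $M_S^\circ\subset M_S$ be the set where all $G_k$, $k\in S$, are open. Its complement is a finite union of closed submanifolds of codimension two. Hence $M_S^\circ$ is connected and dense in $M_S$.

### 3.3 Proof of Theorem 1.1

The next lemma adapts the classical count of zeros on the ovals of a real curve.

**Lemma 3.3.** *Choose interior points $\mu_k$ of finitely many distinct open gaps, and real Floquet pairs $(\psi_k,\chi_k)$ at $\mu_k$ with $\psi_k\in E(\mu_k)$ and $[\chi_k,\psi_k]=1$. The associated functions $v$ are linearly independent.*

*Proof.* Otherwise $3mw'+m'w=0$ for a combination $w=\sum a_kw_k$ with $N\ge1$ nonzero real coefficients. Let $\mathcal C=\sum a_k\mathcal C_k$, with $\mathcal C_k$ as in (2.4). By (2.5), $\mathcal C(\lambda)$ maps $\Sigma(\lambda)$ to itself. It commutes with $M(\lambda)$.

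On 2-jets, $\mathcal C$ is a rational matrix with simple poles of rank one at $\pm\mu_k$. Its limit at infinity has rank at most one, and its adjoint for $[\cdot,\cdot]$ is $\mathcal C(-\lambda)$. Therefore
$$\det\mathcal C(\lambda)=\frac{Q(\lambda^2)}{\prod(\lambda^2-\mu_k^2)},\qquad\deg Q\le N-1 .$$

For $\lambda>0$ write $\det\mathcal C=e_0e$, where $\mathcal C\psi_0=e_0\psi_0$ and $e=\det\mathcal C|_E$. The function $e_0$ has no poles, because $[\chi_k,\psi_0]=0$ at $\mu_k$. At the ends of $G_k$ the matrix $\mathcal C|_E$ commutes with a Jordan block, so $e\ge0$ there. Hence the continuous function $(\lambda-\mu_k)e(\lambda)$ vanishes somewhere in $G_k$. Thus $Q$ has $N$ distinct roots, and $Q=0$.

If $e_0\equiv0$, we look near $\lambda=0$, where the three multipliers are simple. By adjointness, the eigenvalue of $\mathcal C$ on the solution with the smallest multiplier is $e_0(-\lambda)=0$. So $e\equiv0$ in all cases. A singular real matrix commuting with an elliptic $\mathcal M$ is zero. By analyticity $\mathcal C|_E\equiv0$, which contradicts the pole at $\mu_k$. ∎

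Suppose the multipliers at $\lambda$ are simple. By (2.3) and Lemma 2.1, the Hamiltonian vector field of $F(\lambda)$ is a combination of functions $v$ of Floquet pairs at $|\lambda|$. By (3.2), Lemma 2.1(iii) and continuity in $\lambda$, all these fields are tangent to $M_S$, and the $F(\lambda)$ Poisson commute. By Lemma 3.3 their differentials have rank exactly $\nu$ on $M_S^\circ$.

The function $F$ determines $\Delta$, and hence which gaps are open. So the connected components of the level sets of $F$ in $M_S^\circ$, which we call *leaves*, are closed Lagrangian submanifolds of $M_S$. By Lemma 2.1(ii), the vector field (1.1) is tangent to them.

To prove that the leaves are compact, consider
$$I_1:=-\int q=\frac12\int\big((\log X_y)_y^2+X_y^2\big),\qquad I_2:=\int\big(\tfrac12q_y^2-\tfrac43q^3\big).$$
The equations $q_t=-\mathsf L\nabla I_a$ are the translation and the Kaup–Kupershmidt equation $q_t=\mathsf L(q_{yy}+4q^2)$. Both have the Lax form $\mathsf L_t=\mathsf B\mathsf L-\mathsf L\mathsf B$, where $\mathsf B$ is a differential operator with periodic coefficients [16].

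Write a Floquet pair as $(\phi,\tilde\phi)$ in the variable $y$, and put $\tilde w=\phi'\tilde\phi-\phi\tilde\phi'$. Then $\int\tilde w\,q_t=\int\tilde\phi\,\mathsf L_t\phi=0$. By Lemma 2.1(i), the vector $v$ corresponds to $\dot q=-\mu\mathsf L\tilde w+\mathrm{const}\cdot q_y$. Since $\mathsf L$ is skew, $I_1$ and $I_2$ are constant on the leaves.

Now $I_1$ bounds $\|q\|_{H^{-1}}$, and $\|q\|_{L^3}^3\le C\|q\|_{H^{-1}}^{5/4}\|q\|_{H^1}^{7/4}$. So $I_1,I_2$ bound $\|q\|_{H^1}$, and the leaves are compact. The Liouville–Arnold theorem gives (ii) and the action-angle charts.

At $u=1$ each $v_j$ is a multiple of $e^{\mathrm ijx}$, so the tangent space is $H_S$. Unboundedness is proved in Lemma 4.2, and the other assertions follow from Proposition 3.2. ∎

### 3.4 Floquet solutions

Fix a leaf and $\lambda>0$, and let a real $\varphi\in E(\lambda)$ evolve by (2.2). Define $d(\lambda)$ as $-2$ times the asymptotic rate of rotation of $\arg(\varphi'+\mathrm i\varphi)(t,0)$, averaged over the leaf. This is a rotation number in the sense of [12]. Put $d_k=-d_{-k}:=d(\lambda)$ for $\lambda\in G_k$.

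In an open gap, the expanding line of $\mathcal M(\lambda)$ defines a map from the leaf to $\mathbb{RP}^1$. Its degree vector $\ell_k\in\mathbb Z^\nu$ does not depend on $\lambda$, and $d_k=-\omega_0\cdot\ell_k$.

**Lemma 3.4.** *The $\ell_k$, $k\in S$, form a basis of $\mathbb Z^\nu$.*

*Proof.* By connectedness it suffices to consider one leaf. Let $\lambda_k$ be the closed gaps of $u=1$. By (2.3), the linear part of $\mathcal M(\lambda_k)$ at $u=1$ is off-diagonal, with entries proportional to $\hat u(\pm k)$. Hence $\Delta(\lambda_k)^2-4=a_k|\hat u(k)|^2$ up to cubic terms, with $a_k>0$.

For small $\epsilon$, the equations $\Delta(\lambda_k)^2-4=\epsilon^2$, $k\in S$, therefore define a leaf that, after rescaling, is $C^1$ close to a product torus. On it the $k$-th expanding line goes once around $\mathbb{RP}^1$ along the $k$-th circle, and has degree zero along the others. ∎

Let $\tilde X(\theta,y)$ be the diffeomorphism (2.6) of $U_0(\theta,\cdot)$. Since $(m^{1/3})_t+(um^{1/3})_x=0$,
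$$(\omega_0\cdot\partial_\theta+\tilde c(\theta)\partial_y)\tilde X=U_0\circ\tilde X,\qquad\tilde c:=\langle U_0\circ\tilde X\rangle_y .\tag{3.3}$$
We set $c:=\langle\tilde c\rangle_\theta$.

For any family of diffeomorphisms $X(\theta,\cdot)$ put $\mathcal Av:=X_y\,v\circ X$ and $\partial_X:=X_y^{-1}\partial_y$. The chain rule gives
$$\mathcal A\big(\omega\cdot\partial_\theta+J\circ(a\circ X^{-1})\big)\mathcal A^{-1}=\omega\cdot\partial_\theta+\partial_y\circ\frac{a-\omega\cdot\partial_\theta X}{X_y}+R,\tag{3.4}$$
$$R:=3\partial_y\,(X_y-\partial_yX_y^{-1}\partial_y)^{-1}\circ a .$$
By the Lax–Milgram lemma, $R\partial_y$ is bounded on $L^2$. It depends holomorphically on $X_y,a\in C^1$ as long as $\operatorname{Re}X_y>0$.

**Proposition 3.5.** *The $v_j$, $j\in S^\perp$, can be normalized so that*
$$\tilde X_y\,v_j\circ\tilde X=e^{\mathrm ijy}b_j,\qquad(\omega_0\cdot\partial_\theta+J\circ U_0)v_j=\mathrm i\,(j\tilde c+\tilde r_j)v_j .$$
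*The functions $b_j(\theta,y;\xi)$ and $\tilde r_j(\theta;\xi)$ are holomorphic on a complex neighbourhood independent of $j$, where $|b_j-1|+|\tilde r_j|\le C/|j|$. Moreover $d_j=cj+\langle\tilde r_j\rangle_\theta$.*

*Proof.* The function $\chi_-$ is a multiple of $\psi_0\psi_+'-\psi_0'\psi_+$, so $g_k$ does not vanish. For finitely many $k$ we normalize by $g_k(\theta,0)=1$.

For large $k$, the $z_{\pm k}$ vanish on a fixed complex neighbourhood of $\mathbb T^\nu\times\mathcal O$. Lemma A.1 gives solutions $\phi_\pm$ and adjoint solutions $\tilde\phi_\pm$ of the form $e^{\zeta_\pm y}(1+O(1/k))$ and $e^{-\zeta_\pm y}(1+O(1/k))$ in a fixed strip.

Consider the matrices $[\tilde\phi_a,\phi_b]$ and $\langle\tilde\phi_a\phi_b\rangle$. Their diagonal entries are asymptotic to $k^2e^{\mp2\pi\mathrm i/3}$ and to $1$. Their other entries are $k$-th Fourier coefficients of holomorphic functions of size $O(k^2)$, so they are exponentially small. By (2.3), the eigenvectors of $\mathsf A$ and their duals have the same form as $\phi_\pm,\tilde\phi_\pm$ in a smaller strip. Thus, up to a constant,
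$$g_k\circ\tilde X=\tilde X_y^2e^{\mathrm iky}(1+O(1/k)).$$
Since $v=-\frac13(4-\partial_{xx})g'$, this gives the bound on $b_j$.

The evolution (2.2) preserves the Floquet lines, and by continuity it preserves the lines of $\psi_\pm,\chi_\pm$. By Lemma 2.1(ii), the equation for $v_j$ holds with some scalar function $\tilde r_j$. Taking the $j$-th Fourier coefficient in (3.4), and using (3.3), gives $\tilde r_j=O(1/j)$.

Along the evolution $\Omega(v_k,v_{-k})$ is constant, so $\langle\tilde r_k\rangle$ is real. Also $[\chi_-,\psi_-]=1$ is preserved. Hence $\chi_-$ equals $\psi_0\psi_+'-\psi_0'\psi_+$ divided by the Wronskian of $\psi_0,\psi_+,\psi_-$, which is purely imaginary. It follows that $\arg g_k(t,0)=2\arg\psi_+(t,0)+O(1)$ rotates at the rate $-d_k$. Our normalized $g_k(\theta,0)$ has no winding on the leaf, and the last formula follows. ∎

## 4 Non-degeneracy of the frequencies

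Let $k_*:=\min S$. Theorem 1.3 rests on the following proposition.

**Proposition 4.1.** *Suppose that a finite relation $\sum_{k\ge1}n_kd_k+n_\infty c=0$, with real coefficients, holds on $\mathcal O$. Then $n_\infty=0$ and $n_k=0$ for $k>k_*$. The relation also holds at $u=1$, where $d_k=k(4+k^2)/(1+k^2)$.*

By analyticity and connectedness the relation holds on all of $M_S^\circ$. We first extend it to the surface $M_{\{k_*\}}\subset M_S$.

Let points of $M_S^\circ$ converge to $u\in M_{\{k_*\}}$. Their leaves stay in a compact set, because $I_1,I_2$ are bounded. The limit set of these leaves is connected and has the same $F$ as $u$. So it lies in the leaf of $u$ in $M_{\{k_*\}}$, or equals $\{1\}$.

Translations preserve $F$, so that leaf is the circle of translates of $u$, and $u$ is a travelling wave. Rotation numbers are integrals of continuous functions against invariant measures on the projective bundle of $E$. All such measures over a travelling wave give the same value. Hence $d_k$ and $c$ converge to their values at $u$, and the relation holds on $M_{\{k_*\}}$. At $u=1$ the values of $d_k$ are read from (2.2).

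### 4.1 The peakon limit

A circle action on a connected oriented surface has the same isotropy group at all points that are not fixed. Looking at the tangent plane at $1$, we see that the nonconstant elements of $M_{\{k_*\}}$ have minimal period $L:=2\pi/k_*$.

Let $u(x-\alpha t)$ be one of them, and put $p:=\alpha-u$. Equation (1.1) gives $m=A/p^3$ for a constant $A\ne0$. Hence, for a real constant $b^2$,
$$p''=A/p^3+p-\alpha,\qquad p'^2=b^2-2\alpha p+p^2-A/p^2 .\tag{4.1}$$
The maximum principle excludes $A<0$, so $p>0$. Place the minimum $p_0$ of $p$ at $x=0$. Let $p_1$ be its maximum, and put $T:=\int_0^Ldx/p$. We write $\approx$ for equality up to $O(A^\epsilon)$, for some $\epsilon>0$.

**Lemma 4.2.** *There is a sequence in $M_{\{k_*\}}$ along which $A\to0$ and $p^2\asymp A+x^2$ for $|x|\le L/2$. Along it, $\alpha$ and $b$ are $\approx$ positive constants. In particular $T\asymp\log(1/A)$ and $\max m\to\infty$.*

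*Proof.* Since $m>0$ and $\langle m\rangle=1$, we have $0<u\le C$ and $|u'|\le C$. A lower bound on $p_0$ would bound $\log m$ in every $C^N$, so $M_{\{k_*\}}$ would be compact. This is impossible, because its area form $\Omega$ is exact. So $p_0\to0$ along a sequence. Then $1\le\alpha\le C$ and $A=\langle p^{-3}\rangle^{-1}\to0$.

Factor $p^2p'^2=(p-p_0)(p_1-p)(p_2-p)(p+p_3)$, where $p_3>0$ and $p_0+p_1+p_2-p_3=2\alpha$. For small $p_1$ this gives $L\le2\pi\sqrt{p_1/(2\alpha-3p_1)}$. So $p_1$ stays away from zero. Evaluating (4.1) at $p_1<\alpha$ gives $b^2\asymp1$. Evaluating it at $p_0$ gives
$$A/p_0^2=b^2+O(p_0),\qquad p'^2=b^2(1-p_0^2/p^2)(1+O(p)).\tag{4.2}$$
Since $p$ increases on $[0,L/2]$, it follows that $p^2\asymp A+x^2$. Thus
$$\int_{-L/2}^{L/2}m=L,\qquad\int_{-L/2}^{L/2}|x|\,m=O(\sqrt A).\tag{4.3}$$
So $u$ is within $O(\sqrt A)$ of a fixed periodic peakon. The claims on $\alpha=\max u+p_0$ and on $b$ follow. ∎

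Look for solutions of (2.2) of the form $e^{(1/\lambda-z)t}\psi(x-\alpha t)$. Then $z$ is an eigenvalue, with eigenvector $(\psi,\psi',\psi'')$, of
$$\begin{pmatrix}\lambda^{-1}+p'&-p&-\lambda^{-1}\\-u&0&-p\\p'-\lambda pm&-\alpha&-p'\end{pmatrix}.$$
This matrix commutes with the monodromy $M_L$ over the period $L$. By (4.1), its characteristic equation and its first two rows give
$$z^3-\frac{z^2}\lambda-b^2z+\lambda A+\frac{\alpha^2}\lambda=0,\qquad\frac{\psi'}\psi=\frac{\alpha/\lambda-zp+pp'}{p^2-z/\lambda}.\tag{4.4}$$
From the definitions,
$$c=\alpha-L/T,\qquad d_{k_*}=\alpha k_*,\qquad d(\lambda)=\alpha n(\lambda)\pm2\operatorname{Im}z\ \text{ if }\pm\operatorname{Im}(\psi'/\psi)>0 .\tag{4.5}$$

**Lemma 4.3.** *Put $t:=2/(bT)$ and $\beta_k:=\pi(k-k_*)/k_*$. Let $\kappa(t,\beta)$ be the solution, analytic near $t=0$, of*
$$\kappa=t\big(\beta+\arctan\kappa+\arctan(\kappa/2)\big).\tag{4.6}$$
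*For $k>k_*$ we have $d_k\approx\alpha k-b\,\kappa(t,\beta_k)$. For $k\le k_*$ we have $d_k\approx\mathrm{const}$ along a subsequence.*

*Proof.* *The case $k>k_*$.* For $T^{-2}\le\kappa\le1$ put
$$z_0:=b\Big(\sqrt{(4+\kappa^2)/12}+\mathrm i\kappa/2\Big),\qquad\lambda:=(b^2z_0-z_0^3)/A .$$
Then $\lambda$ is real, $\lambda\asymp1/A$, and the cubic has a root $z\approx z_0$. Note that $|p^2-z/\lambda|\ge C^{-1}\kappa p^2$, and that powers of $T$ do not affect $\approx$. By (4.4),
$$\mathcal I:=-\int_0^L\frac{\psi'}\psi\,dx=zT+\int_{-L/2}^{L/2}\frac{z^2/(\lambda p)-\alpha/\lambda}{p^2-z/\lambda}\,dx .$$

The term containing $\alpha$ is $\approx0$, and so is the contribution of $\{p>A^{1/4}\}$. On the remaining interval substitute $\varsigma=\operatorname{sgn}(x)\sqrt{1-p_0^2/p^2}$. By (4.2),
$$\frac{dx}p=\frac{(1+O(p))\,d\varsigma}{b(1-\varsigma^2)},\qquad\frac{\lambda p_0^2}z\approx1-\frac{z^2}{b^2}.$$
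Therefore
$$\mathcal I\approx zT+\frac zb\int_{-1}^1\frac{d\varsigma}{\varsigma^2-z^2/b^2}=zT+\log\frac{z-b}{z+b}.$$
Since $(z_0-b)(\bar z_0+b)=\frac{b^2}3(\kappa+\mathrm i)(\kappa+2\mathrm i)$, we get
$$\frac{\pi n(\lambda)}{k_*}=\operatorname{Im}\mathcal I\approx\frac\kappa t+\pi-\arctan\kappa-\arctan\frac\kappa2 .$$
By the intermediate value theorem, $n(\lambda)=k$ for some $\kappa\approx\kappa(t,\beta_k)$. Now use (4.5) with the lower sign.

*The case $k\le k_*$.* For $k=k_*$ the claim follows from (4.5), so let $k<k_*$. By (4.3), for bounded $\lambda$ we have $M_L(\lambda)\approx M^0(\lambda)$, the monodromy of a point mass $L$. This matrix is affine in $\lambda$, with trace $1+2\cosh L+\lambda L(\cosh L-1)$.

As $\lambda\to+\infty$, the two smaller multipliers of $M^0$ have sum tending to $-1$ and positive product tending to $0$. So they are negative and distinct at some $\lambda_*$. For small $A$ it follows that $n(\lambda_*)\ge k_*$, and hence $\lambda_k<\lambda_*$.

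At $\lambda_k$, two multipliers of $M_L$ have ratio $e^{2\pi\mathrm ik/k_*}\ne1$. For $M^0$, the product $\prod_{a\ne a'}(\varrho_a-e^{2\pi\mathrm ik/k_*}\varrho_{a'})$ is a polynomial in $\lambda$ that does not vanish at $0$. Along a subsequence, $\lambda_k$ is therefore $\approx$ one of its roots. The roots of the cubic in (4.4) are then $\approx$ constants, and (4.5) concludes the proof. ∎

### 4.2 Proof of Proposition 4.1 and of Theorem 1.3

Insert Lemma 4.3 and (4.5) in the relation. Since $A^\epsilon=O(t^N)$ for all $N$, the analytic function
$$\sum_{k>k_*}n_k\,\kappa(t,\beta_k)+n_\infty Lt/2$$
equals a constant to infinite order along a sequence $t\to0$. Hence it vanishes identically.

By Lagrange inversion in (4.6), the coefficient of $t^{2N}$ in $\kappa(t,\beta)$ is an odd polynomial in $\beta$ of degree $2N-1$. Indeed, its leading coefficient is the coefficient of $\kappa^{2N-1}$ in $\arctan\kappa+\arctan(\kappa/2)$, which is nonzero. Thus $\sum_{k>k_*}n_k\beta_k^{2N-1}=0$ for all $N\ge1$. The $\beta_k$ are positive and distinct, so these $n_k$ vanish. Then $n_\infty=0$. This proves Proposition 4.1.

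By Lemma 3.4, the functions $\omega_0\cdot\ell$ are exactly the integer combinations of the $d_k$, $k\in S$. The first assertion of Theorem 1.3 follows, since $d_{k_*}\not\equiv0$.

Any other relation in that theorem reduces to $Nd_{k_*}+d_j=0$ or $Nd_{k_*}+d_j-d_{j'}=0$, with $N\in\mathbb Z$ and $|j|,|j'|<k_*$. At $u=1$ the sequence $d_j=j+3j/(1+j^2)$ is odd and increasing. So the only possibility is $d_{j_1}+d_{j_2}=d_{k_*}$ with $0<j_1,j_2<k_*$, that is,
$$k_*-j_1-j_2=3\Big(\frac{j_1}{1+j_1^2}+\frac{j_2}{1+j_2^2}-\frac{k_*}{1+k_*^2}\Big).$$
No denominator is divisible by $3$, so this integer is a multiple of $3$. But the right side lies strictly between $0$ and $3$. ∎

## 5 The KAM scheme

We use analytic smoothing as in [21] and complex neighbourhoods of parameter sets as in [22]. The tangential directions are treated through approximate isotropy, as in [3, 19].

Let $k_0$ be the integer of Lemma 6.1, which depends only on the chart. Put
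$$\tau_0:=k_0(\nu+1),\qquad\tau_1:=k_0(2\nu+3),\qquad\tau:=k_0(2\nu+3+\tau_1).$$
Fix $\gamma>0$ and let $\mathcal O_0:=\{\xi\in\mathcal O:|\omega_0\cdot\ell|\ge\gamma|\ell|^{-\tau_0}\ \forall\ell\ne0\}$. For $\mathcal O'\subset\mathcal O$, let $\mathcal O'[\delta]$ be its complex $\delta^{\tau+3}$-neighbourhood.

At scale $\delta$ we work on the strip of width $\sigma+\delta$.

- If $f$ is analytic, we take $\sigma>0$ small and $f_\delta:=f$.
- Otherwise we take $\sigma=0$. We modify $f$ away from the range of $U_0$ so that it is periodic in $u$, and let $f_\delta$ be its Fourier truncation at order $1/\delta$. On strips of width $O(\delta)$, each derivative of $f_\delta$ is bounded, and each derivative of $f_\delta-f_{\delta/2}$ is $O(\delta^N)$ for all $N$.

Put $\mathsf f:=u^2/2+\varepsilon\partial_uf_\delta$.

### 5.1 The three equations

A *state* is a tuple $(X,\rho,\omega,c,\Phi,\mathcal N)$, holomorphic in $\xi$ and real for real arguments, where:

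- $X-y$ and $\rho$ are functions on $\mathbb T^{\nu+1}$, with $\langle\rho\rangle_y=1$;
- $\omega\in\mathbb C^\nu$ and $c\in\mathbb C$;
- $\Phi(\theta)$ is invertible, and $\Phi^{\pm1}-1$ have order $-1$;
- $\mathcal N$ is independent of $\theta$, has order $-1$, and $c\partial_y+\mathcal N=B\oplus\operatorname{diag}_{j\in S^\perp}(\mathrm id_j)$, with $B$ acting on $H_S$.

The $d_j$ of a state are allowed to be complex. Put
$$V:=\rho/X_y,\qquad U:=V\circ X^{-1},\qquad a:=\mathsf f_u(X,V),\qquad D:=\omega\cdot\partial_\theta+c\partial_y .$$
Let $\mathcal F:=\omega\cdot\partial_\theta U+J\mathsf f(x,U)$, and let $\mathcal L$ be its linearization in $U$. With $R$ as in (3.4), the *residuals* are
$$\begin{aligned}E_1&:=DX-a,\\ E_2&:=\mathcal A\mathcal F=\omega\cdot\partial_\theta\rho+\partial_y\Big(\big(1+3(1-\partial_X^2)^{-1}\big)\mathsf f(X,V)-V\,\omega\cdot\partial_\theta X\Big),\\ E_3&:=\Phi^{-1}(D+R)\Phi-D-\mathcal N .\end{aligned}$$
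The operator $E_3$ has order $-1$. By (3.4),
$$\mathcal A\mathcal L\mathcal A^{-1}=D+R-\partial_y\circ(E_1/X_y).\tag{5.1}$$
The symplectic form becomes
$$\Omega_X(h_1,h_2)=\big\langle h_2\,\big(1-3(4-\partial_X^2)^{-1}\big)\partial_y^{-1}h_1\big\rangle_y .\tag{5.2}$$
All estimates are made on these expressions in $y$, which do not involve $X^{-1}$. Identities derived in the variable $x$ for real $\xi$ extend to complex $\xi$ by analyticity.

**Lemma 5.1 (Initial state).** *For small $\delta_0$ there is a state on $\mathcal O_0[\delta_0]$ with $U=U_0$, with the unperturbed $\omega_0,c,d_j$, and with $B^2=0$. Its residuals are at most $C(|\varepsilon|+e^{-1/\delta_0})$. The state, $\Phi^{-1}$, $1/\operatorname{Re}X_y$ and each of their derivatives are bounded on a fixed strip, independently of $\delta_0$.*

*Proof.* Let $\Pi_K$ be the Fourier truncation at $K=\delta_0^{-2}$. Solve, with zero average,
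$$\omega_0\cdot\partial_\theta y_0=\Pi_K\tilde c-c,\qquad\omega_0\cdot\partial_\theta\alpha_j=\Pi_K\tilde r_j-\langle\tilde r_j\rangle .$$
On $\mathcal O_0[\delta_0]$ the diophantine condition holds with $\gamma/2$ for $|\ell|\le K$. So $y_0$ and $j\alpha_j$ are uniformly bounded, with their derivatives.

Set $X:=\tilde X(\theta,y+y_0)$ and $\rho:=\mathcal AU_0$. Index the angles and actions by $S$, and define
$$\Phi\cos ky:=\mathcal A\partial_{\theta_k}U_0,\qquad\Phi\sin ky:=\mathcal A\partial_{\xi_k}U_0,\qquad\Phi e^{\mathrm ijy}:=e^{\mathrm ijy-\mathrm i\alpha_j}b_j(\theta,y+y_0).$$
By Proposition 3.5 and (2.1), $\Phi-1$ has order $-1$. For real arguments $\Phi$ is injective, by (3.2) and Proposition 3.2. By the Fredholm alternative and compactness, it is uniformly invertible there and on a thin strip.

Put $B\cos ky:=0$ and $B\sin ky:=-\sum_{l\in S}\partial_{\xi_k}\omega_{0,l}\cos ly$. Differentiating the equation of $U_0$ in $\theta$ and $\xi$ shows that $B$ represents $\mathcal L$ on $H_S$ when $\varepsilon=0$.

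For $\varepsilon=0$, (3.3) gives $E_1=-eX_y$, where $e:=\tilde c-\Pi_K\tilde c$. By (5.1) and Proposition 3.5, $E_3$ is the sum of $-e\Phi^{-1}[\partial_y,\Phi]$, of $-e\partial_y|_{H_S}$ and of $\operatorname{diag}\,\mathrm i(\tilde r_j-\Pi_K\tilde r_j)$. These terms are $O(e^{-1/\delta_0})$. The perturbation adds $O(\varepsilon)$. ∎

We call a state *admissible* if, on its domain, it is within $\delta_0$ of the initial state, together with its derivatives in all variables up to order $s+k_0+5$. For $\sigma=0$, reality then gives $\operatorname{Im}(X,V)=O(\delta)$, so the bounds on $f_\delta$ apply.

The *divisors at scale $\delta$* are the following numbers, where $|\ell|\le K:=\delta^{-2}$ and $j,j'\in S^\perp$:
$$\begin{aligned}&\omega\cdot\ell+ch,&&h\in\mathbb Z,\ |h|\le K,\ (\ell,h)\ne0,\\&\omega\cdot\ell+d_j,&&|j|\le K,\\&\omega\cdot\ell+d_j-d_{j'},&&0<|j-j'|\le K .\end{aligned}\tag{5.3}$$

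### 5.2 The iteration

**Lemma 5.2 (KAM step).** *There is $C_0=C_0(\nu,\tau)$ such that the following holds for $\delta\le\delta_0$ small. Consider an admissible state on the strip of width $\sigma+\delta$. Assume that its residuals are at most $\eta$, where $e^{-1/\sqrt\delta}\le\eta\le\delta^{2C_0}$. Assume also that $\|B^2\|\le\delta^{4\tau}$ and that all divisors (5.3) have modulus at least $\delta^\tau$.*

*Then, on the strip of width $\sigma+3\delta/4$, there is a new state at distance at most $\delta^{-C_0}\eta$. Its residuals are at most $\delta^{-C_0}\eta^2$, and its block $B_+$ satisfies $\|B_+^2\|\le\delta^{-C_0}\eta$.*

*Proof.* Here $O(\cdot)$ includes a fixed power of $1/\delta$ and allows a reduction of the strip by a small fraction of $\delta$. Fourier tails beyond $K$ are $O(\eta^2)$.

*The linear equations.* Let $|t|\ge\delta^\tau$. Since $B^2$ and $(\operatorname{ad}B)^3$ have norm at most $C\delta^{4\tau}$, the inverses of $\mathrm it\pm B$ and of $\mathrm it+\operatorname{ad}B$ are bounded by $C\delta^{-3\tau}$.

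Let $\Pi_0$ be the average in $\theta$, followed by the projection on $H_S$. It follows that $D+\mathcal N$ has an inverse of size $O(1)$ on the functions in $\ker\Pi_0$ with modes $|\ell|,|j|\le K$.

For an operator $Q$, let $[Q]$ be the $\theta$-average of its $H_S$ block and of its remaining diagonal entries. Let $\Pi_KQ$ keep the modes $|\ell|\le K$, with $|j-j'|\le K$ in the normal block and with normal index at most $K$ in the mixed blocks. By (2.1), the equation
$$[D+\mathcal N,Y]=[Q]-\Pi_KQ\tag{5.4}$$
has a solution $Y=O(|Q|)$ of order $-1$.

*The tangential block.* Put $\hat T:=\Phi^{-1}\mathcal A\partial_\theta U$, which has $\nu$ columns, and $\hat E:=\Phi^{-1}E_2$. Define the $\mathbb C^\nu$-valued functional
$$\mathsf T\hat h:=\langle\Omega_X(\mathcal A\partial_\theta U,\Phi\hat h)\rangle_\theta .$$
We have $\mathcal L\partial_\theta U=\partial_\theta\mathcal F$. Since $\mathcal L$ is Hamiltonian, we also have
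$$\omega\cdot\partial_\theta\,\Omega(v_1,v_2)=\Omega(\mathcal Lv_1,v_2)+\Omega(v_1,\mathcal Lv_2).$$
Moreover $\Omega(\partial_{\theta_k}U,\partial_{\theta_l}U)$ and $\Omega(\partial_{\theta_k}U,\mathcal F)$ are sums of $\theta$-derivatives. With (5.1), these facts give
$$(D+\mathcal N)\hat T=O(\eta),\qquad\mathsf T(D+\mathcal N)\hat h=O(\eta\|\hat h\|),\qquad\mathsf T\hat T=0,\qquad\mathsf T\hat E=0 .\tag{5.5}$$
Let $W:=\Pi_0\hat T$. By (5.5), the quantities $\hat T-W$, $BW$, $\mathsf TW$ and $\mathsf TB$ are $O(\eta)$.

In the initial state, $W$ consists of the cosines and $\mathsf T$ is invertible on the span of the sines. By admissibility, each $e\in H_S$ has a linear decomposition
$$e=W\alpha+e',\qquad|\alpha|\le C|e|,\qquad|e'|\le C|\mathsf Te|+O(\eta|e|),\tag{5.6}$$
with $e'$ in the span of the sines. Applying this to the columns of $B$ gives $B^2=O(\eta)$.

*Correction of the torus.* Solve $(D+\mathcal N)\hat h=\Pi_0\hat E-\Pi_K\hat E$, so that $\hat h=O(\eta)$. By (5.5), $\mathsf T\Pi_0\hat E=O(\eta^2)$. By (5.6), $\Pi_0\hat E=-W\dot\omega+O(\eta^2)$ with $\dot\omega=O(\eta)$. Hence $h:=\Phi\hat h$ satisfies
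$$E_2+(D+R)h+\dot\omega\cdot\mathcal A\partial_\theta U=O(\eta^2).$$
Next find a function $\beta$ and a constant $\dot c$, both $O(\eta)$, such that
$$D\beta+\dot c=-\Pi_K\Big(X_y^{-1}\big(E_1+\dot\omega\cdot\partial_\theta X-\mathsf f_{uu}(X,V)\,h/X_y\big)\Big).$$
Add to $X,\rho,\omega,c$ the increments
$$\dot X:=X_y\beta,\qquad\dot\rho:=h+\partial_y(\rho\beta),\qquad\dot\omega,\qquad\dot c .$$
They correspond to $\mathcal A\dot U=h$ and $\dot V=h/X_y+V_y\beta$. The first variations of the residuals are
$$\begin{aligned}\dot E_1&=X_y(D\beta+\dot c)+\dot\omega\cdot\partial_\theta X-\mathsf f_{uu}h/X_y+\beta\,\partial_yE_1,\\ \dot E_2&=(D+R)h+\dot\omega\cdot\mathcal A\partial_\theta U+\partial_y\big(E_2\beta-E_1h/X_y\big).\end{aligned}$$
By Taylor's formula the new $E_1,E_2$ are $O(\eta^2)$.

*Correction of the frame.* Let $Q$ be the third residual computed with the new $X,\rho,\omega,c$ and the old $\Phi,\mathcal N$. Since $E_3=\Phi^{-1}([D,\Phi]+R\Phi)-\mathcal N$, we have $Q=O(\eta)$ as an operator of order $-1$. Solve (5.4), and set $\Phi_+:=\Phi(1+Y)$ and $\mathcal N_+:=\mathcal N+[Q]$. The new third residual is
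$$(1+Y)^{-1}\big(Q-\Pi_KQ+[D_+-D,Y]+QY-Y[Q]\big)=O(\eta^2).$$
Finally $B_+=B+O(\eta)$. All the operations preserve reality and holomorphy. ∎

**Proposition 5.3 (Iteration).** *Let $\mathtt a$ be large, then $\delta_0$ small, and $|\varepsilon|\le\delta_0^{\mathtt a+1}$. Put $\delta_n:=2^{-n}\delta_0$. There are admissible states at scale $\delta_n$, defined on $\mathcal O_n[\delta_n]$, where*
$$\mathcal O_{n+1}:=\{\xi\in\mathcal O_n:\ \text{all divisors of state $n$ at scale $\delta_n$ have modulus}\ \ge2\delta_n^\tau\}.$$
*Their residuals are bounded by numbers $\eta_n\le\delta_n^{\mathtt a}$, and $\eta_n=O(\delta_n^N)$ for every $N$. Consecutive states differ by at most $\delta_n^{-C_0}\eta_n$.*

*Proof.* Start from Lemma 5.1. By admissibility, the divisors have Lipschitz constant at most $C\delta_n^{-2}$ in $\xi$. So their modulus is at least $\delta_n^\tau$ on $\mathcal O_{n+1}[\delta_n]$. Apply Lemma 5.2 there, and replace $f_{\delta_n}$ by $f_{\delta_{n+1}}$. Let $\eta_n$ be the size of the residuals plus $e^{-1/\sqrt{\delta_n}}$. Then
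$$\eta_{n+1}\le\delta_n^{-C_0}\eta_n^2+C_N\delta_n^N\qquad\text{for all }N .$$
For large $\mathtt a$ this gives $\eta_{n+1}\le\delta_{n+1}^{\mathtt a}$, and Lemma 5.2 gives the required bound on $B^2$.

By Cauchy's estimates, the derivatives of the increment that enter admissibility are at most $\delta_n^{\mathtt a-C}$ on the next domain, with $C$ independent of $\mathtt a$. Their sum is less than $\delta_0$, which closes the induction. Finally, a bound $\eta_n=O(\delta_n^N)$ improves to $O(\delta_n^{2N-C_0})$, so it holds for every $N$. ∎

## 6 Measure estimates and conclusions

Consider the three types of functions in (5.3) for the unperturbed tori, with no upper bound on the indices. Put $h=j$ for the second type and $h=j-j'$ for the third. Let $\mathfrak F$ be the family of these functions divided by $|\ell|+|h|$. We use the compactness argument of [2] and the sublevel estimate of [23].

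**Lemma 6.1.** *There are $k_0\ge1$ and $c_1,C>0$ such that every real $\phi$ within $c_1$ of $\mathfrak F$ in $C^{k_0+1}(\mathcal O)$ satisfies*
$$|\{\xi\in\mathcal O:|\phi(\xi)|<t\}|\le Ct^{1/k_0}\qquad\text{for all }t>0 .$$

*Proof.* By Proposition 3.5, $\mathfrak F$ is a bounded family of holomorphic functions near $\mathcal O$. Since $d_j=cj+O(1/j)$, each limit point of $\mathfrak F$ either belongs to $\mathfrak F$ or is a nontrivial real combination of $\omega_0$ and $c$. By Theorem 1.3, no element of the closure vanishes identically.

By compactness there is $k_0$ such that $\max_{|\alpha|\le k_0}|\partial^\alpha\phi(\xi)|$ has a positive lower bound, uniformly in $\phi\in\mathfrak F$ and $\xi\in\mathcal O$. This persists under small perturbations. So on each ball of a fixed small radius, some directional derivative of $\phi$ of order at most $k_0$ is bounded away from zero. The one-dimensional sublevel estimate and Fubini's theorem give the claim. ∎

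**Lemma 6.2.** *The set $\mathcal O_\infty:=\bigcap_n\mathcal O_n$ satisfies $|\mathcal O\setminus\mathcal O_\infty|\le C(\gamma^{1/k_0}+\delta_0)$.*

*Proof.* Lemma 6.1 and the choice of $\tau_0$ give $|\mathcal O\setminus\mathcal O_0|\le C\gamma^{1/k_0}$.

Multiply the $n$-th increments of $\omega$, $c$ and $j(d_j-cj)$ by a cutoff that equals one on $\mathcal O_{n+1}$ and is supported in $\mathcal O_{n+1}[\delta_n]$. This extends these quantities, for each state, to all of $\mathcal O$. For large $\mathtt a$ the extensions are within $\delta_0$ of the unperturbed ones in $C^{k_0+1}$. So Lemma 6.1 applies to the real parts of the normalized divisors.

At step $n$ write $\delta=\delta_n$. As in [9], we use two thresholds to deal with the infinitely many pairs $j,j'$. First discard the parameters for which a divisor of the first type is smaller than $\delta^{\tau_1}$. Their measure is at most $CK^{\nu+1}\delta^{\tau_1/k_0}=C\delta$.

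For the other parameters, a divisor of the third type exceeds $\delta^{\tau_1}/2$ whenever $|j|,|j'|\ge C\delta^{-\tau_1}$. At most $CK^{\nu+1}\delta^{-\tau_1}$ divisors remain. Each is smaller than $2\delta^\tau$ on a set of measure at most $C\delta^{\tau/k_0}$. Hence $|\mathcal O_n\setminus\mathcal O_{n+1}|\le C\delta_n$. ∎

**Proof of Theorem 1.2.** Let $\xi\in\mathcal O_\infty$. By Proposition 5.3 and Cauchy's estimates, the states converge in $C^\infty$. If $\sigma>0$ they converge on the strip of width $\sigma$. The limit has zero residuals, so $U(\omega t,x)$ solves (1.2). The conditions defining the $\mathcal O_n$ make $\omega$ diophantine. Let $\gamma$, and then $\delta_0$, tend to zero slowly with $\varepsilon$, and take $\mathcal O_\varepsilon:=\mathcal O_\infty$. Admissibility and Lemma 6.2 give (i).

Put $\Psi:=\mathcal A^{-1}\Phi$. All iterated commutators of $\Phi^{\pm1}$ with $\partial_y$ are bounded, so $\Psi^{\pm1}$ are bounded on every $H_0^p$. Formula (5.1) and $E_3=0$ give the conjugation. In the limit $B^2=0$ and $\hat T=W$. By (5.6), the range of $B$ lies in that of $W$, and $\Psi W=\partial_\theta U$.

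It remains to show that the $d_j$ are real. The function $e_j(\theta):=\Omega_X(\Phi e^{\mathrm ijy},\Phi e^{-\mathrm ijy})$ satisfies
$$\omega\cdot\partial_\theta e_j=\mathrm i(d_j-\bar d_j)e_j .$$
Since $\Phi-1$ has order $-1$, (5.2) gives $e_j=(\mathrm ij)^{-1}+O(j^{-2})$, uniformly in $\delta_0$. For the finitely many remaining $j$, we have $e_j\ne0$ by (3.2) and admissibility. A bounded nonzero solution of this equation forces $d_j\in\mathbb R$.

In the smooth case the constants depend on $f$ only through bounds on its derivatives, which gives the stated uniformity. ∎

**Proof of Theorem 1 and Corollary 2.** By Theorem 1.1(iii), the set $\mathcal V$ meets every torus of some chart. Theorem 1.2 with $s=4$ then gives Theorem 1.

For the corollary, write $u=\varkappa\tilde u(\varkappa t,x)$. Then $\tilde u$ solves (1.2) with $\varepsilon=\varkappa^{-\vartheta}$ and density $\varkappa^{\vartheta-3}f(x,\varkappa\tilde u)$. These densities are bounded in $C^\infty$ near the range of $U_0>0$, so Theorem 1.2 applies. ∎

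## A A technical lemma

The following Lyapunov–Schmidt reduction is analogous to the one for Hill's operator in [14]. As in [17], the Floquet exponent is a second unknown.

**Lemma A.1.** *Let $q$ range over a ball of complex $L^2$. For all large $k$ there are holomorphic functions $z_{\pm k}(q)=\hat q(\pm k)+O(1/k)$ with the following properties.*

*(i) If $q$ comes from $u\in\mathcal U$, then $G_k$ is nonempty. It is a point, at which $\mathcal M=\pm1$, if and only if $z_{\pm k}=0$.*

*(ii) Suppose that $z_{\pm k}=0$ and that $q$ is bounded and holomorphic in a strip. Then, for some $\eta$, the equations $\mathsf L\phi=\eta\phi$ and $\mathsf L\tilde\phi=-\eta\tilde\phi$ have Floquet solutions*
$$\phi_\pm=e^{\zeta_\pm y}(1+O(1/k)),\qquad\tilde\phi_\pm=e^{-\zeta_\pm y}(1+O(1/k)),$$
*where $\zeta_\pm=\zeta\pm\mathrm ik/2$ and $\zeta=-k/(2\sqrt3)+O(1)$. The remainders are periodic, and the bounds are uniform in a smaller strip.*

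*Proof.* Write $\phi=\sum\phi_ne^{\zeta_ny}$, with $n\in\mathbb Z+k/2$ and $\zeta_n=\zeta+\mathrm in$. The equation becomes
$$(\zeta_n^3-\eta)\phi_n+\sum_{n'}(\zeta_n+\zeta_{n'})\,\hat q(n-n')\,\phi_{n'}=0 .$$
For a small constant $c_0$, consider the polydisc
$$|\zeta+k/(2\sqrt3)|\le c_0,\qquad|\eta-(k/\sqrt3)^3|\le c_0k^2 .$$
Factoring the cubic gives $|\zeta_n^3-\eta|\ge C^{-1}(k+|n|)^2\big||n|-k/2\big|$ there, for $n\ne\pm k/2$.

Use the norm $\sum(1+|n|/k)|\phi_n|$. Divide the equations with $n\ne\pm k/2$ by their diagonal terms. The potential term then has operator norm at most
$$\frac Ck\,\sup_{n'}\sum_{n\ne\pm k/2}\frac{|\hat q(n-n')|}{\big||n|-k/2\big|}\le\frac Ck .$$
So these equations determine the modes $n\ne\pm k/2$ as $O(1/k)$ linear functions of $\phi_{\pm k/2}$. The two remaining equations have the matrix
$$\mathcal S=\begin{pmatrix}\zeta_+^3-\eta+O(k)&2\zeta\hat q(k)+O(1)\\2\zeta\hat q(-k)+O(1)&\zeta_-^3-\eta+O(k)\end{pmatrix}.$$
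Divided by $k^2$, the diagonal entries are $O(1/k)$ close to an invertible affine map of $(\zeta,\eta/k^2)$ that vanishes at the centre. So they have a unique common zero, which is holomorphic in $q$ and real for real $q$. Define $z_{\pm k}$ as the off-diagonal entries at this zero, divided by $2\zeta$.

(i) For real $q,\zeta,\eta$ we have $\det\mathcal S=|\mathcal S_{11}|^2-|\mathcal S_{12}|^2$. Each zero of the determinant gives a real Floquet solution
$$e^{\zeta y}\big(\cos(ky/2+\alpha)+r(y)\big),\qquad|r|+|r'|/k=O(1/k).$$
This solution has exactly $k$ zeros per period, so the corresponding $\lambda$ belongs to $G_k$.

If $z_k=0$, such solutions fill a plane, and $\mathcal M=\pm1$. By (3.1) this point is all of $G_k$. If $z_k\ne0$, the determinant is negative at one point and positive on the boundary of the real part of the polydisc. It then has infinitely many zeros, with at most three for each $\eta$. So $G_k$ is infinite.

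(ii) Here $\mathcal S=0$. Let $\phi_\pm$ be the solutions with $(\phi_{k/2},\phi_{-k/2})$ equal to $(1,0)$ and $(0,1)$. The estimate above still holds with the additional weight $e^{\sigma|n\mp k/2|}$, for small $\sigma>0$. This gives the bound in a strip. By duality the kernel at $(-\zeta,-\eta)$ is also two-dimensional, and the same argument gives $\tilde\phi_\pm$. ∎
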